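\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Proof}{\noindent{\bf Proof:} }
\newcommand{\ProofEnd}{\hfill$\square$\medbreak}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{center}
{\LARGE\bf Volume Growth, Dimension at Infinity\\[1ex]
and Rigidity for Manifolds with\\[1ex]
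Nonnegative Ricci Curvature}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

Let $M^n$ be a complete, connected, noncompact Riemannian manifold with nonnegative Ricci curvature, and let $V(r)$ be the volume of the ball of radius $r$ about a point $p$. The theorems of Calabi and Yau [Yau] and of Bishop place $V(r)$ between $cr$ and $Cr^n$ for $r\ge1$. At either extreme, the growth rate governs the shape of the {\em asymptotic cones}, which are the pointed measured Gromov-Hausdorff limits
$$
(Y,y,\nu)=\lim_{i\to\infty}\big(R_i^{-1}M,\;p,\;Vol/V(R_i)\big),\qquad R_i\to\infty .
$$
When the growth is Euclidean, Cheeger and Colding proved that $Y$ is an $n$-dimensional metric cone [ChCo1, ChCo2]. When it is linear, Sormani proved that Busemann level sets have sublinear diameter growth, so that $Y$ is a ray or a line [So1].

In this paper we treat all the growth rates in between. By $\dim Y$ we always mean the {\em rectifiable dimension} of Colding and Naber, the integer $k$ such that the tangent cones at almost every point of $Y$ are $\RR^k$ [CoNa].

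\begin{theorem}\label{Main}
Suppose $\limsup_{r\to\infty}V(r)/r^k<\infty$. Then every asymptotic cone of $M$ has $\dim Y\le k$. If $\dim Y=k$, then $Y$ is a metric cone with vertex $y$, it is an $\RCD(0,k)$ space, and $\nu$ is a multiple of $k$-dimensional Hausdorff measure.
\end{theorem}

Ye asked whether the order of volume growth bounds the dimension of some, or of every, asymptotic cone [Ye, Problem 1.1], tracing the question to an exercise of Gromov. He proved that {\em some} cone obeys such a bound when all the cones are assumed to be metric cones. For subquadratic growth he obtained one-dimensional cones, given a lower bound on the volumes of unit balls. He also conjectured that, if unit balls do not collapse, then $V(r)=o(r^k)$ forces {\em every} cone to have dimension less than $k$. For the rectifiable dimension, which is one of the notions he proposes, the next theorem proves this conjecture without the noncollapsing hypothesis. It also compares volume and dimension at the same scales.

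\begin{theorem}\label{Dim}
If $R_i^{-1}M$ converges to an asymptotic cone of dimension $k$, then
$$
\liminf_{i\to\infty}\frac{V(R_i)}{R_i^k}>0 .
$$
\end{theorem}

The case $k=1$ is the bound of Calabi and Yau, and $\RR^k\times T^{n-k}$ shows that the exponent is sharp. So each dimension has its own notion of minimal growth.

\begin{definition}\label{MinGrowth}
{\em $M$ has {\em minimal volume growth of order $k$} if there are $R_i\to\infty$ such that $R_i^{-1}M$ converges to a cone of dimension $k$ and $V(R_i)/R_i^k$ is bounded.}
\end{definition}

Our rigidity theorem [Theorem~\ref{Rigid}] says that one such sequence controls all the asymptotic cones of $M$. Their dimensions are at most $k$, and those of dimension $k$ are noncollapsed metric cones.

The plan of the proof is taken from [So1]. There, a volume attached to the Busemann function is monotone, and minimal growth bounds it. It is therefore almost constant far out, and this is converted into almost rigidity. For $1<k<n$ neither that volume nor the Bishop-Gromov quotient will serve. In Section 1 we construct a nondecreasing function $D(t)$ which, up to a bounded error, is given by
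$$
D(R^2)\;\approx\;2\int\log Vol\big(B_{\sqrt R}(x)\big)\,H_{R^2}(p,x)\,dx\;-\;\log V(R),
$$
where $H$ is the heat kernel. Thus $D$ compares a large ball with typical balls of the intermediate radius $\sqrt R$.

The definition of $D$ combines Ni's version of Perelman's entropy [Ni] with the information carried by a partition of unity. The partition is moved by the heat flow transport of Kim and Milman [KiMi], to which we add a small diffusion. Its cost is measured by a Fisher information metric. Fisher metrics of the heat kernel itself have recently been used by Ge, to prove upper bounds on volume [Ge], and by Chow and Koirala [ChKo].

In Section 2 we prove a reverse Bishop-Gromov inequality for balls that almost split at a single scale [Theorem~\ref{Reverse}], and deduce Theorem~\ref{Dim}. A related infinitesimal result, that all regular points of a limit space have the same dimension, is due to Ren [Ren]. In Section 3 we show that minimal volume growth bounds $D$, and we prove Theorems~\ref{Rigid} and~\ref{Main}.

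Section 4 contains an application to Milnor's conjecture that $\pi_1(M)$ is finitely generated. The conjecture is false in general [BNS, WuYa], and true for linear volume growth [So2]. Navarro, Pan and Zhu asked whether it holds for growth of order less than two [NPZ]. The rigidity theorem allows us to include the critical order.

\begin{theorem}\label{Milnor}
If $\limsup_{r\to\infty}V(r)/r^2<\infty$, then $\pi_1(M)$ is finitely generated.
\end{theorem}

We make no claim about the Hausdorff dimension of cones with $\dim Y<k$. In general it can exceed the rectifiable dimension [PaWe].

For the calculus on limit spaces, see [Gi] and [AmHo].

\section{Heat Flow and Monotonicity}

\subsection{Background on Heat Kernels and Limit Spaces}

Constants $C$ and terms $O(1)$ depend only on $n$ unless other parameters are shown. Spatial integrals are taken against $\nu$, which on $M$ is a constant multiple of the volume. We write $V(x,r)=\nu(B_r(x))$. The Bishop-Gromov inequality gives
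\begin{equation}\label{BG}
|\log V(x,r)-\log V(z,r)|\le n\log\big(1+d(x,z)/r\big).
\end{equation}
Asymptotic cones are $\RCD(0,n)$ spaces, and the facts in the next two paragraphs hold on them as well as on $M$.

\medskip\noindent{\bf Heat flow.}
Let $P_t$ be the heat semigroup. It preserves mass, does not increase Lipschitz constants, and satisfies $\|\nabla P_t\psi\|_\infty\le Ct^{-1/2}\|\psi\|_\infty$. For $0<\epsilon\le1$ its kernel obeys
\begin{equation}\label{Gauss}
\frac{e^{-d(x,z)^2/(4-\epsilon)t}}{C(\epsilon)V(x,\sqrt t)}\le H_t(x,z)\le
\frac{C(\epsilon)\,e^{-d(x,z)^2/(4+\epsilon)t}}{V(x,\sqrt t)},
\end{equation}
and $\sqrt t\,|\nabla_zH_t|$ has the same upper bound [LiYau, JLZ]. For a probability density $h$, put $\Ent(h)=\int h\log h$ and $I(h)=\int|\nabla h|^2/h$. If $h$ has finite entropy and second moment, then $I(P_th)$ is nonincreasing and
\begin{equation}\label{deB}
\Ent(h)-\Ent(P_th)=\int_0^tI(P_sh)\,ds\le tI(h);
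\end{equation}
see [AGS]. We abbreviate $H_t(p,\cdot)$ to $H_t$, and set
$$
S(t)=-\Ent(H_t),\qquad I(t)=I(H_t),\qquad W(t)=S(t)-tI(t).
$$
By (\ref{Gauss}) and (\ref{deB}), $I$ is continuous, $S'=I$, $dW=-t\,dI\ge0$, and
\begin{equation}\label{SW}
tI(t)\le C,\qquad S(t),\,W(t)=\log V(p,\sqrt t)+O(1).
\end{equation}

\medskip\noindent{\bf The Bochner inequality.}
Let $\cA$ be the set of bounded Lipschitz functions which differ by a constant from an element of the $L^2$ domain $D(\Delta)$. It is closed under products and smooth compositions. For $\phi,\psi\in\cA$ we have $\Hess\phi\in L^2$ and $\ip{\nabla\phi}{\nabla\psi}\in W^{1,2}$, and the usual chain and product rules hold [Gi]. For $v\in\cA$ put
$$
\Gamma_v(\phi,\psi)=\int\Big(\Delta\phi\,\dv(v\nabla\psi)-\Hess\phi(\nabla\psi,\nabla v)\Big).
$$
Integrating $\Delta\phi\ip{\nabla\psi}{\nabla v}$ by parts shows that $\Gamma_v$ is symmetric. For $v\ge0$,
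\begin{equation}\label{Boch}
\Gamma_v(\phi,\phi)\ge\int\Big(|\Hess\phi|^2+\tfrac1n(\Delta\phi-\tr\Hess\phi)^2\Big)v .
\end{equation}
On $M$ this is Bochner's formula. On $Y$, whose tangent module has dimension $\dim Y$, it is Han's inequality for $\RCD(0,n+1)$ spaces [Han]. It extends from test functions to $\cA$ by heat flow approximation.

\medskip\noindent{\bf Convergence.}
When rescalings of $M$ converge to $Y$, the heat kernels converge locally uniformly [AHT]. Suppose that $\phi_i\to\phi$ strongly in $L^2$ and that $\Delta\phi_i$ is bounded in $L^2$. Then $\phi\in D(\Delta)$, the $\Delta\phi_i$ converge weakly in $L^2$ to $\Delta\phi$, and $\phi_i\to\phi$ strongly in $W^{1,2}$. For two such sequences, $\ip{\nabla\phi_i}{\nabla\psi_i}$ converges strongly in $L^1$ [AmHo].

\subsection{Partitions and the Volumes of Small Balls}

\begin{definition}{\em
An {\em $m$-partition} is an $m$-tuple $\rho=(\rho_j)$ of Lipschitz functions on $M$ with $\inf\rho_j>0$ and $\sum\rho_j=1$. Its {\em Fisher metric} is
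$$
J=\sum_j\frac{d\rho_j\otimes d\rho_j}{\rho_j}.
$$
Given a probability density $h$ and $\tau>0$, let $q_j=\int\rho_jh$ and
$$
\cM(\rho;h)=\sum_j\int\rho_j\log\frac{\rho_j}{q_j}\;h,\qquad
\cF(\rho;h)=\int(\tr J)\,h,\qquad \cE_\tau=\cM-\tau\cF .
$$
Let $N_m(h,\tau)$ be the supremum of $\cE_\tau(\rho;h)$ over all $m$-partitions, and let $N=\sup_mN_m$.}
\end{definition}

Constant partitions show that $N_m\ge0$. By cutting off and using dominated convergence, we may restrict the supremum to partitions with every $\rho_j=1/m$ outside a compact set. Note that $N_m$ is unchanged if $\nu$ is rescaled, or if distances and $\sqrt\tau$ are rescaled together.

The quantity $\cM$ is the mutual information between a random point and its label $j$. The penalty $\tau\cF$ prevents the label from locating the point much more accurately than $\sqrt\tau$. The next lemma makes this precise.

\begin{lemma}\label{Static}
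Let $h$ be a probability density with finite second moment. Suppose $v,s>0$ and $\Lambda\ge1$ satisfy
$$
h\le\Lambda/v,\qquad \Ent(h)\ge-\log v-\Lambda,\qquad s^2I(h)\le\Lambda .
$$
Then for every $m$,
$$
\Big|N_m(h,s^2)-\log m+\int\log^+\frac{mV(x,s)}{v}\;h\Big|\le C(\Lambda).
$$
In particular, for $0<s\le R$,
\begin{equation}\label{Nheat}
N(H_{R^2},s^2)=\log V(p,R)-\int\log V(x,s)\,H_{R^2}+O(1).
\end{equation}
\end{lemma}

\Proof
Rescale $\nu$ so that $v=1$. By (\ref{BG}), $\log V(x,s)$ is integrable against $h$.

For the lower bound, take a maximal $s$-separated set $\{x_i\}$, and put
$$
\psi_i=(2-d(\cdot,x_i)/s)^+,\qquad \phi_i=\psi_i^2\Big/\sum_l\psi_l^2,\qquad a_i=\int\phi_ih .
$$
At most $C$ of the $\phi_i$ are nonzero at any point, and $\sum|\nabla\phi_i|^2/\phi_i\le Cs^{-2}$. Give each $i$ a label $j(i)\in\{1,\dots,m\}$ and let $\rho_j=\sum_{j(i)=j}\phi_i$. Then $\cF\le Cs^{-2}$ and $\sum\rho_j\log\rho_j\ge-C$.

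If the labels are independent and uniform, the expected value of $q_{j(i)}$ is at most $a_i+1/m$. By Jensen's inequality some labelling therefore satisfies
$$
\sum_jq_j\log q_j=\sum_ia_i\log q_{j(i)}\le\sum_ia_i\log(a_i+1/m).
$$
On the support of $\phi_i$ we have $a_i\le C\Lambda V(x,s)$. So the right side is at most
$$
-\log m+\int\log^+(mV(x,s))\,h+C(\Lambda).
$$
Replacing $\rho_j$ by $(1-\eta)\rho_j+\eta/m$ and letting $\eta\to0$ proves the lower bound.

For the upper bound, let $\rho$ be any $m$-partition and $g_j=\rho_jh/q_j$. Since $\sum\nabla\rho_j=0$,
$$
\sum q_j\Ent(g_j)=\Ent(h)+\cM,\qquad \sum q_jI(g_j)=I(h)+\cF .
$$
Applying (\ref{deB}) to each $g_j$, we get
$$
\cE_{s^2}(\rho;h)\le2\Lambda+\sum_jq_j\Ent(P_{s^2}g_j).
$$
Let $\Omega=\{x:mV(x,s)\ge1\}$, $q_j'=\int_{M\setminus\Omega}\rho_jh$ and $q'=\sum q_j'$. The density $P_{s^2}g_j$ is a mixture of the kernels $H_{s^2}(x,\cdot)$, $x\in\Omega$, and of one density bounded by $\Lambda/q_j'$. Convexity of the entropy and (\ref{Gauss}) give
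$$
q_j\Ent(P_{s^2}g_j)\le\int_\Omega\log\frac C{V(x,s)}\,\rho_jh+q_j'\log\frac{\Lambda}{q_j'} .
$$
Now sum over $j$, using $-\sum q_j'\log q_j'\le q'\log m+1$. This proves the upper bound.

By (\ref{Gauss}) and (\ref{SW}), the hypotheses hold for $H_{R^2}$ with $v=V(p,R)$ and $\Lambda=C$. Letting $m\to\infty$, monotone convergence gives (\ref{Nheat}).
\ProofEnd

\subsection{Transporting a Partition}

A {\em heat curve} is a family $h_t$, $0\le t\le T$, of the form $P_tg$ or $P_{T-t}g$. We set $\sigma=1$ in the first case and $\sigma=-1$ in the second, so that $\partial_th=\sigma\Delta h$. The initial density $g$ is required to be either a heat kernel $H_{t_0}$ or the normalized square of a smooth compactly supported function.

The functions $h_t$ are uniformly bounded and Lipschitz, and they form a continuous curve in $D(\Delta)$. The function $I(h_t)$ is monotone. It is also continuous: at positive heat times by (\ref{Gauss}), and at heat time zero by lower semicontinuity.

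To keep all coefficients bounded we will work with
$$
u=h_t+\delta,\qquad f=-\log u,\qquad I_\delta(t)=\int|\nabla h_t|^2/u,\qquad 0<\delta\le1 .
$$
The following calculation is valid on $M$ and, for heat kernels, on $Y$.

\begin{lemma}\label{Deriv}
Let $u$ be as above, or $u\equiv1$. Let $\kappa(t)>0$ be continuous and $b=\kappa+\sigma$. Suppose $\rho$ is uniformly Lipschitz, bounded, and bounded away from zero, that $\rho$ minus a constant lies in $L^2_tD(\Delta)\cap H^1_tL^2$, and that
\begin{equation}\label{PDE}
\partial_t\rho=\kappa\Delta\rho-b\ip{\nabla f}{\nabla\rho}.
\end{equation}
Put $w=\log\rho$ and $v=\rho u$. Then $\int|\nabla w|^2v$ is absolutely continuous in $t$, with derivative
$$
-2\kappa\,\Gamma_v(w,w)-2b\int\Hess f(\nabla w,\nabla w)\,v .
$$
\end{lemma}

\Proof
The integral equals $4\int|\nabla\sqrt\rho|^2u$, and $\sqrt\rho$ has the same regularity as $\rho$. Mollifying in time shows that it is absolutely continuous, with derivative
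$$
-8\int\partial_t\sqrt\rho\;\dv(u\nabla\sqrt\rho)+4\int|\nabla\sqrt\rho|^2\partial_tu
=-2\int\partial_tw\,\dv(v\nabla w)+\int|\nabla w|^2\partial_tv .
$$
From (\ref{PDE}),
$$
\partial_tw=\kappa\Delta w+\kappa|\nabla w|^2-b\ip{\nabla f}{\nabla w},\qquad
\partial_tv=\dv\big(v(\kappa\nabla w-\sigma\nabla f)\big).
$$
Substitute these, and integrate by parts in every term except the one containing $\kappa\Delta w$. Since $\sigma-b=-\kappa$, the result is
\begin{align*}
&-2\kappa\int\Delta w\,\dv(v\nabla w)+2\kappa\int\Hess w(\nabla w,\nabla w-\nabla f)\,v\\
&\qquad-2b\int\Hess f(\nabla w,\nabla w)\,v .
\end{align*}
Finally, $v(\nabla w-\nabla f)=\nabla v$.
\ProofEnd

Apply the lemma with weight $1$, with $\kappa=1$, and with $P_tg+\delta$ in the role of $\rho$. By (\ref{Boch}), along any heat curve,
\begin{equation}\label{Idelta}
-\frac\sigma2\,I_\delta'\ \ge\ \int\Big(|\Hess f|^2+\tfrac1n(\Delta f-\tr\Hess f)^2\Big)u .
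\end{equation}
As $\delta\downarrow0$, the functions $I_\delta(t)$ increase to $I(h_t)$, uniformly in $t$ by Dini's theorem.

\begin{proposition}\label{Transport}
Let $h_t$ be a heat curve on $M$, and let $\tau(t)>0$ be a $C^1$ function with $\kappa=-\tau'>0$. Put $b=\kappa+\sigma$. Let $\rho^0$ be an $m$-partition equal to $1/m$ outside a compact set. For each $\delta$ there are $m$-partitions $\rho^t$ such that
\begin{align*}
\cE_{\tau(t)}(\rho^t;h_t)\ \ge\ \cE_{\tau(0)}(\rho^0;h_0)&-\int_0^t\frac{\tau b^2}{4\kappa}\,|dI(h)|\\
&+\int_0^t\frac{\tau}{2\kappa}\int\big|2\kappa J+b\Hess f\big|^2u\;-\;o(1).
\end{align*}
Here $o(1)\to0$ as $\delta\to0$, uniformly for $t\in[0,T]$.
\end{proposition}

\Proof
We evolve each $\rho_j$ by (\ref{PDE}). The drift $b\nabla f$ is bounded, and a change of time makes the diffusion coefficient constant. Moreover $P_t$ maps $L^2\cap L^\infty$ to the bounded Lipschitz functions in $W^{1,2}$, with norm $O(t^{-1/2})$ for bounded $t$. So Duhamel iteration gives a unique solution with $\rho_j-1/m$ bounded in the latter space. Maximal $L^2$ regularity then puts $\rho_j-1/m$ in $L^2_tD(\Delta)\cap H^1_tL^2$.

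Uniqueness gives $\sum\rho_j=1$. Let $\eta=\min_j\inf\rho_j^0$. Testing (\ref{PDE}) against $(\eta-\rho_j)^+$ and using Gronwall's inequality gives $\rho_j\ge\eta$. Also
$$
\frac d{dt}\int(\rho_j-1/m)^2u=-2\kappa\int|\nabla\rho_j|^2u ,
$$
so $\int_0^T\!\int|\nabla\rho_j|^2u$ is bounded independently of $\delta$.

We first follow $\cM$. For a smooth function $\beta$ on $[\eta,1]$, integration by parts gives
$$
\frac d{dt}\int\beta(\rho_j)h=-\kappa\int\beta''(\rho_j)|\nabla\rho_j|^2h-b\int\beta'(\rho_j)\ip{\nabla\rho_j}{\nabla h}\frac\delta u .
$$
By Cauchy-Schwarz, the time integral of the absolute value of the last term is at most a fixed multiple of
$$
\Big(\int_0^T\!\!\int\delta^2|\nabla h|^2/u^3\Big)^{1/2}.
$$
This tends to zero with $\delta$, since the integrand is dominated by $|\nabla h|^2/h$. Taking $\beta(z)=z$ shows that each $q_j$ changes by $o(1)$. Taking $\beta(z)=z\log z$ and using $h\le u$, we get
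\begin{equation}\label{Mchange}
\cM(\rho^t;h_t)\ge\cM(\rho^0;h_0)-\int_0^t\kappa F-o(1),\qquad F(t):=\int(\tr J)\,u .
\end{equation}

Next we follow $F$. Let $w_j=\log\rho_j$. Since $\sum\Hess\rho_j=0$, we have $\sum\rho_j\Hess w_j=-J$. By Jensen's inequality, $\sum\rho_j|\Hess w_j|^2\ge|J|^2$. Lemma~\ref{Deriv}, (\ref{Boch}) and (\ref{Idelta}) now give
\begin{align*}
F'&\le-2\kappa\int|J|^2u-2b\int\ip{\Hess f}{J}u\\
&\le\frac{b^2}{4\kappa}|I_\delta'|-\frac1{2\kappa}\int|2\kappa J+b\Hess f|^2u .
\end{align*}
Because $(\tau F)'=-\kappa F+\tau F'$, the term $\int\kappa F$ cancels when we subtract $\tau F$ from (\ref{Mchange}).

It remains to remove $\delta$ from the other terms. We have $\cF(\rho^t;h_t)\le F(t)$ and $F(0)=\cF(\rho^0;h_0)+o(1)$. The monotone functions $I_\delta$ converge uniformly to $I(h)$. Hence $\int_0^t\alpha|dI_\delta|\to\int_0^t\alpha|dI(h)|$ uniformly in $t$, for any continuous $\alpha$.
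\ProofEnd

We run the heat kernel backwards, so that $\sigma=-1$, drop the square term, and take suprema. If $0<t_0<t_1$ and $\tau>0$ is a $C^1$ function of the heat time with $0<\tau'\le1$, then $b^2\le1$, and we obtain
\begin{equation}\label{Back}
N(H_{t_1},\tau(t_1))\le N(H_{t_0},\tau(t_0))+\int_{t_0}^{t_1}\frac{\tau}{4t\tau'}\,dW .
\end{equation}

\begin{theorem}\label{Mono}
The function
$$
D(t)=W(t)-2N(H_t,\sqrt t)
$$
is nondecreasing on $[1,\infty)$. For every $p\in M$ and $0<r\le R$,
\begin{equation}\label{Three}
\log V(p,r)+\log V(p,R)\le2\int\log V(x,\sqrt{rR})\,H_{R^2}(p,x)+C .
\end{equation}
\end{theorem}

\Proof
If $\tau=\sqrt t$, then $\tau/4t\tau'=1/2$, so the first claim is (\ref{Back}). For the second, rescale so that $r=1$. By (\ref{Nheat}), (\ref{BG}) and (\ref{Gauss}), $N(H_1,1)\le C$. Now evaluate $D(1)\le D(R^2)$ using (\ref{SW}) and (\ref{Nheat}).
\ProofEnd

\section{Volume Growth and Dimension}

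We want to bound the integral in (\ref{Three}) when $M$ looks $k$-dimensional at scale $R$. Splitting maps control only most points of a single ball. So we first localize the integral, and then absorb the uncontrolled points by iteration.

\subsection{Localizing the Heat Kernel Average}

\begin{lemma}\label{Local}
Suppose $V(q,1)=1$, $\Lambda\ge1$ and $d(p,q)\le2\Lambda$. Then for $0<s\le1$ and real $m\ge1$,
$$
\int\log^+\big(mV(x,s)\big)H_{\Lambda^2}(p,x)\le C(\Lambda)\Big(1+\int_{B_1(q)}\log^+\big(mV(x,s)\big)\Big).
$$
\end{lemma}

\Proof
We may take $m$ to be an integer. Let $g$ be the normalized square of a smooth cutoff function which is supported in $B_1(q)$, equals $1$ on $B_{1/2}(q)$, and has gradient at most $C$. Then $g\le C$, $I(g)\le C$ and $\Ent(g)\ge0$.

Put $T=2\Lambda^2$. Apply Proposition~\ref{Transport} with $\sigma=1$ and with $\tau$ decreasing linearly from $s^2$ to $s^2/2$. Then $\kappa=s^2/2T$ and $\tau b^2/4\kappa\le2T$, so
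$$
N_m(g,s^2)\le N_m(P_Tg,s^2/2)+2T\,I(g).
$$
By (\ref{deB}), Lemma~\ref{Static} applies to both $g$ and $P_Tg$, with $v=1$ and constants depending on $\Lambda$. Together with volume doubling it gives
$$
\int\log^+\big(mV(x,s)\big)P_Tg\le\int\log^+\big(mV(x,s)\big)g+C(\Lambda).
$$
Finally, write $d=d(p,x)$. By (\ref{Gauss}) with $\epsilon=1$,
$$
H_{\Lambda^2}(p,x)\le C(\Lambda)e^{-d^2/5\Lambda^2},\qquad
P_Tg(x)\ge C(\Lambda)^{-1}e^{-(d+3\Lambda)^2/6\Lambda^2}.
$$
Hence $H_{\Lambda^2}(p,\cdot)\le C(\Lambda)P_Tg$, and the lemma follows.
\ProofEnd

\subsection{Almost Splitting and a Reverse Volume Comparison}

Let $1\le k\le n$. We say that $B_R(q)$ is {\em $(k,\epsilon)$-split} if $B_{R/\epsilon}(q)$ is $\epsilon R$-close, in the pointed Gromov-Hausdorff sense, to a ball of the same radius in a product $\RR^k\times Z$, where $Z$ is a length space.

We recall the following result of Cheeger and Colding [ChCo1]; see also [BPS]. For each $\vartheta>0$ there is $\epsilon(n,\vartheta)>0$ such that, if $B_1(q)$ is $(k,\epsilon)$-split, then there is a harmonic map $U:B_4(q)\to\RR^k$ with $|\nabla U|\le L=L(n)$ and
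\begin{equation}\label{Split}
\int_{B_4(q)}\big(|G-\Id|+|\Hess U|^2\big)\le\vartheta\,V(q,4),\qquad G_{ab}=\ip{\nabla U_a}{\nabla U_b}.
\end{equation}

\begin{lemma}\label{Most}
For each $\eta>0$ there are $\epsilon>0$ and $A\ge1$, depending only on $n$ and $\eta$, with the following property. If $B_1(q)$ is $(k,\epsilon)$-split and $V(q,1)=1$, then for all $0<s\le1$,
$$
\nu\{x\in B_1(q):V(x,s)>As^k\}\le\eta .
$$
\end{lemma}

\Proof
Take $U$ as in (\ref{Split}), with $\vartheta\le1$ to be chosen. Let $\chi=\phi\,\beta(G)$. Here $\phi$ is a cutoff function equal to $1$ on $B_2(q)$ and supported in $B_3(q)$. The cutoff $\beta$ equals $1$ where $|G-\Id|\le1/4$ and vanishes where $|G-\Id|\ge1/2$.

Let $\omega=U_*(\chi\nu)$. For $\zeta\in C_c^\infty(\RR^k)$, since $U$ is harmonic,
\begin{align*}
\int_{\RR^k}\partial_a\zeta\,d\omega&=\sum_b\int\chi\,(G^{-1})_{ab}\ip{\nabla(\zeta\circ U)}{\nabla U_b}\\
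&=-\sum_b\int(\zeta\circ U)\,\ip{\nabla(\chi(G^{-1})_{ab})}{\nabla U_b}.
\end{align*}
By (\ref{Split}) this is at most $C\sup|\zeta|$ in absolute value. So $\omega$ has a density of bounded variation, with $BV$ norm at most $C$. The Sobolev inequality and interpolation with $L^1$ bound this density in $L^{1+1/n}$. Thus $\omega(E)\le C|E|^{1/(n+1)}$ for every Borel set $E\subset\RR^k$.

The function $\omega_s(z)=s^{-k}\omega(B_{Ls}(z))$ has Lebesgue integral at most $C$. Therefore
$$
\omega\{\omega_s>A/2\}\le CA^{-1/(n+1)} .
$$
Discard the points $x\in B_1(q)$ where $\chi(x)<1$, and those where the average of $\chi$ over $B_s(x)$ is less than $1/2$. By (\ref{Split}), Fubini's theorem and doubling, these have measure at most $C\vartheta$. At the remaining points,
$$
V(x,s)\le2\int_{B_s(x)}\chi\le2s^k\omega_s(U(x)).
$$
So the set in the statement has measure at most $C\vartheta+CA^{-1/(n+1)}$.
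\ProofEnd

\begin{theorem}\label{Reverse}
There are $\epsilon(n)>0$ and $C(n)$ such that, if $B_R(q)$ is $(k,\epsilon)$-split, then
$$
\frac{V(x,r)}{V(q,R)}\le C\Big(\frac rR\Big)^k\qquad\text{for all }x\in B_{2R}(q)\text{ and }0<r\le R .
$$
\end{theorem}

\Proof
Normalize so that $R=1$ and $V(q,1)=1$. Put
$$
a(x,s)=\log^+\frac{V(x,s)}{s^k},\qquad \bar a(s)=\sup_{x\in B_2(q)}a(x,s)<\infty .
$$
For $p\in B_2(q)$, apply (\ref{Three}) with $r=s^2$, and then Lemma~\ref{Local} with $\Lambda=1$ and $m=s^{-k}$. Since $V(p,1)\ge C^{-1}$, we find a constant $C_1(n)$ such that
$$
\bar a(s^2)\le C_1\Big(1+\int_{B_1(q)}a(x,s)\Big)\qquad\text{for }0<s\le1 .
$$
Take $\eta=1/(2C_1)$ in Lemma~\ref{Most}. Then
$$
\bar a(s^2)\le\tfrac12\,\bar a(s)+C_1(1+\log A).
$$
On $[1/4,1]$ we have $\bar a\le C$ by doubling. Every smaller radius is reached from $[1/4,1/2]$ by repeated squaring, so $\bar a\le C$ on $(0,1]$.
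\ProofEnd

\subsection{The Proof of the Dimension Bound}

\begin{proposition}\label{Info}
Suppose $R_i^{-1}M\to Y$ and $\dim Y=k$. There is a constant $C_Y$ such that, for all large $i$ and all $0<\tau\le R_i^2$,
$$
N(H_{R_i^2},\tau)\ge\frac k2\log\frac{R_i^2}{\tau}-C_Y .
$$
\end{proposition}

\Proof
Choose a point of $B_1(y)$ whose tangent cones are $\RR^k$, and points $q_i\in M$ converging to it. There is a $\Lambda\ge1$ such that $B_{R_i/\Lambda}(q_i)$ is $(k,\epsilon(n))$-split for all large $i$. Rescale so that $R_i=\Lambda$ and $V(q_i,1)=1$. Then $d(p,q_i)\le2\Lambda$.

For $s\le1$, Theorem~\ref{Reverse} and Lemma~\ref{Local} give
$$
\int\log^+\frac{V(x,s)}{s^k}\,H_{\Lambda^2}(p,x)\le C(\Lambda).
$$
Since $V(p,\Lambda)\ge C^{-1}$, formula (\ref{Nheat}) yields $N(H_{\Lambda^2},s^2)\ge k\log(1/s)-C(\Lambda)$. For $1\le s\le\Lambda$ it is enough that $N\ge0$.
\ProofEnd

\noindent{\bf Proof of Theorem~\ref{Dim}:}
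Take $\tau=R_i$ in Proposition~\ref{Info}. By Theorem~\ref{Mono} and (\ref{SW}),
\begin{equation}\label{Dbound}
D(1)\le D(R_i^2)\le\log\frac{V(R_i)}{R_i^k}+2C_Y+C
\end{equation}
for all large $i$.
\ProofEnd

\section{Minimal Volume Growth and Rigidity}

In this section we prove the following theorem. Its conclusions apply to cones obtained from any sequence of scales, and not only the sequence in Definition~\ref{MinGrowth}.

\begin{theorem}\label{Rigid}
Suppose $M$ has minimal volume growth of order $k$. Then every asymptotic cone $(Y,y,\nu)$ satisfies $\dim Y\le k$ and
$$
C^{-1}r^k\le\nu(B_r(y))\le Cr^k\qquad\text{for all }r>0 .
$$
If $\dim Y=k$, then $Y$ is an $\RCD(0,k)$ space, it is a metric cone with vertex $y$, and $\nu$ is a multiple of $\mathcal H^k$.
\end{theorem}

Fix $R_i$ as in Definition~\ref{MinGrowth}. By (\ref{Dbound}), the monotone function $D$ is bounded, so
\begin{equation}\label{Dlim}
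\lim_{t\to\infty}D(t)\quad\text{exists and is finite.}
\end{equation}
We will prove two opposing estimates for $f=-\log H_t$ on an asymptotic cone. The mean square of $\Hess f$ is at most $k/4t^2$ [Lemma~\ref{Fisher} and (\ref{Upper})], while $\Hess f\ge\Id/2t$ [Proposition~\ref{Convex}]. In dimension $k$ both must be equalities.

\subsection{The Growth Rate of the Entropy}

\begin{lemma}\label{Fisher}
On $M$ we have $tI(t)\to k/2$ as $t\to\infty$. On every asymptotic cone, $I(t)=k/2t$ for all $t>0$.
\end{lemma}

\Proof
Let $c$ be continuous, with compact support in $(1,\infty)$ and $|c|\le1/2$. Define $\tau$ by
$$
\tau(1)=1,\qquad \frac{\tau'}{\tau}=\frac1{2t(1-c)} .
$$
Then $\tau\le t$ and $0<\tau'\le1$ on $[1,\infty)$. Take $T=R_i^2$ beyond the support of $c$. Below, $K$ denotes constants independent of $c$ and $i$.

By (\ref{Back}), (\ref{SW}) and minimal growth,
$$
N(H_T,\tau(T))\le K+\frac12\int_1^T(1-c)\,dW\le K+\frac k4\log T-\frac12\int c\,dW .
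$$
By Proposition~\ref{Info},
$$
N(H_T,\tau(T))\ge\frac k4\log T-\frac k4\int\frac c{1-c}\,\frac{dt}t-K .
$$
Since $c/(1-c)\le c+2c^2$, we conclude that
\begin{equation}\label{Ltwo}
\int c\,\Big(dW-\frac k2\frac{dt}t\Big)\le K+k\int c^2\,\frac{dt}t .
\end{equation}

We claim that for each $c_0\in C_c(0,\infty)$,
$$
\int c_0(t/T)\Big(dW-\frac k2\frac{dt}t\Big)\to0\qquad\text{as }T\to\infty .
$$
If not, this integral has absolute value at least some $\epsilon>0$ along a sequence $T_j\to\infty$. We may assume that the functions $c_0(t/T_j)$ have disjoint supports in $(1,\infty)$. Choose $a>0$ with $a|c_0|\le1/2$ and $ka\int c_0^2\,dt/t\le\epsilon/2$. Insert $c=a\sum_{j\le l}\pm c_0(t/T_j)$, with the appropriate signs, into (\ref{Ltwo}). This gives $la\epsilon/2\le K$ for every $l$, which is absurd.

The rescalings of $dW$ thus converge weakly to $\frac k2\,dt/t$, which has no atoms. So for fixed $A>1$,
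$$
T\big(I(T)-I(AT)\big)=\int_T^{AT}\frac Tt\,dW\ \longrightarrow\ \frac k2\Big(1-\frac1A\Big).
$$
As $TI(AT)\le C/A$, the first assertion follows.

Along a sequence of rescalings converging to $Y$, the entropies $S(t)$ converge, by (\ref{Gauss}) and the convergence of heat kernels. Hence $S(t)-S(1)=\frac k2\log t$ on $Y$, and we differentiate.
\ProofEnd

\subsection{Almost Optimal Partitions and Convexity}

The next lemma says that an almost optimal partition at a fine scale must resolve every large-scale direction. Otherwise we could improve the partition by subdividing it.

\begin{lemma}\label{Resolve}
Let $h_i$ be heat kernels on rescalings of $M$, with $I(h_i)$ bounded. Let $\tau_i\to0$, and let $\rho^i$ be partitions, with Fisher metrics $J_i$, such that
$$
\eta_i:=N(h_i,\tau_i)-\cE_{\tau_i}(\rho^i;h_i)\to0 .
$$
If $\phi_i\in D(\Delta)$ have compact support and $|\nabla\phi_i|+|\Delta\phi_i|\le L$, then
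$$
\liminf_{i\to\infty}\int\Big(2\tau_iJ_i(\nabla\phi_i,\nabla\phi_i)-|\nabla\phi_i|^2\Big)h_i\ge0 .
$$
\end{lemma}

\Proof
We drop the index $i$. Fix $0<a<1$ and a Lipschitz function $\psi$ with $|\psi|\le1$. Let $\psi_j=q_j^{-1}\int\psi\rho_jh$, and replace each $\rho_j$ by the two functions $\rho_j(1\pm a\psi)/2$.

The function $\beta(z)=\sum_\pm\frac{1\pm z}2\log(1\pm z)$ has $\beta''\ge1$. So the subdivision increases $\cM$ by
$$
\sum_j\int\big(\beta(a\psi)-\beta(a\psi_j)\big)\rho_jh\ \ge\ \frac{a^2}2\sum_j\int(\psi-\psi_j)^2\rho_jh .
$$
It increases $\cF$ by $\int a^2|\nabla\psi|^2(1-a^2\psi^2)^{-1}h$. Since $\cE_\tau$ can increase by at most $\eta$,
$$
\sum_j\int(\psi-\psi_j)^2\rho_jh\le\frac{2\tau}{1-a^2}\int|\nabla\psi|^2h+\frac{2\eta}{a^2}.
$$
Apply this to the real and imaginary parts of $z=\exp(\sqrt{-1}\,a\phi/\sqrt\tau)$, and define $z_j$ in the same way as $\psi_j$. Write
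$$
E=\int|\nabla\phi|^2h,\qquad X=2\tau\int J(\nabla\phi,\nabla\phi)\,h .
$$
Then
\begin{equation}\label{Var}
v:=\sum_j\int|z-z_j|^2\rho_jh\le\frac{2a^2E}{1-a^2}+\frac{4\eta}{a^2}.
\end{equation}

Integration by parts gives
$$
\sum_j\int\bar z_j(z-z_j)\,\dv(\rho_jh\nabla\phi)=-\frac{\sqrt{-1}\,a}{\sqrt\tau}\sum_j\int\bar z_jz\,|\nabla\phi|^2\rho_jh .
$$
Since $|\bar z_jz-1|=|z-z_j|$, the last sum has modulus at least $E-L^2\sqrt v$. On the left we have $|z_j|\le1$ and
$$
\dv(\rho_jh\nabla\phi)=\Big(\ip{\nabla\log\rho_j}{\nabla\phi}+\Delta\phi+\ip{\nabla\log h}{\nabla\phi}\Big)\rho_jh .
$$
So by Cauchy-Schwarz,
$$
a\,(E-L^2\sqrt v)\le\sqrt v\,\Big(\sqrt{X/2}+\sqrt\tau\,L\big(1+I(h)^{1/2}\big)\Big).
$$
Pass to a subsequence along which $E\to E_\infty$ and $X\to X_\infty$; there is nothing to prove if $X_\infty=\infty$. Insert (\ref{Var}), let $i\to\infty$, divide by $a$, and let $a\to0$. We get $E_\infty\le\sqrt{E_\infty X_\infty}$, so $E_\infty\le X_\infty$.
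\ProofEnd

On a cone $Y$, the function $-\log H_t$ agrees on each bounded set with an element of $\cA$. Its Hessian and Laplacian are therefore defined almost everywhere.

\begin{proposition}\label{Convex}
On every asymptotic cone, and for every $t>0$,
$$
2t\,\Hess(-\log H_t)\ge\Id\qquad\nu\text{-almost everywhere.}
$$
\end{proposition}

\Proof
Let $M_i=r_i^{-1}M$, with the measures $Vol/V(r_i)$, converge to $Y$. Call a function $\phi$ on $Y$ {\em admissible} if it is the uniform limit of functions $\phi_i\in D(\Delta)$ on $M_i$ which are supported in balls of a fixed radius about $p$ and have $|\phi_i|+|\nabla\phi_i|+|\Delta\phi_i|$ uniformly bounded. Fix such a $\phi$, and fix $0<t_0<t_1$.

On $M_i$ let $\tau(t)=\sqrt t/r_i$ and $\kappa=\tau'=\tau/2t$. Then $W(t)-2N(H_t,\tau(t))$ equals $D(r_i^2t)$ plus a constant. Choose a partition, constant outside a compact set as in Proposition~\ref{Transport}, whose value is within $1/i$ of $N(H_{t_1},\tau(t_1))$. Transport it backwards to $t_0$. Take $\delta=\delta_i\le1/i$ so small that the error term is at most $1/i$.

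Index the resulting partitions by the heat time $t\in[t_0,t_1]$. With $u=H_t+\delta_i$ and $f=-\log u$, Proposition~\ref{Transport} gives
\begin{align*}
&\Big[N(H_t,\tau(t))-\cE_{\tau(t)}(\rho^t;H_t)\Big]
+\int_t^{t_1}\frac{ds}{4s}\int\big|2\tau J-2s(1-\kappa)\Hess f\big|^2u\\
&\qquad\le\frac12\big(D(r_i^2t_1)-D(r_i^2t)\big)+\frac2i .
\end{align*}
The right side tends to zero by (\ref{Dlim}), and both terms on the left are nonnegative.

Because the first term tends to zero, Lemma~\ref{Resolve} applies at each $t$. Because the second does, we may replace $2\tau J$ by $2t(1-\kappa)\Hess f$ after integrating in time. Using $u\ge H_t$ and Fatou's lemma, we obtain
\begin{equation}\label{Weak}
\liminf_{i\to\infty}\int_{t_0}^{t_1}\Big(2t(1-\kappa)\int\Hess f(\nabla\phi_i,\nabla\phi_i)\,u-\int|\nabla\phi_i|^2H_t\Big)dt\ge0 .
\end{equation}

To pass to the limit we use the identity
$$
\int\Hess f(\nabla\phi,\nabla\phi)\,u=\int\Big(\ip{\nabla u}{\nabla\phi}\Delta\phi+\frac{\ip{\nabla u}{\nabla\phi}^2}u-\frac12|\nabla\phi|^2\Delta u\Big).
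$$
It follows by integration by parts, on $M_i$ and on $Y$. By Section 1.1, the functions $\ip{\nabla u}{\nabla\phi_i}$ and $|\nabla\phi_i|^2$ are uniformly bounded and converge strongly in $L^1$, hence in $L^2$. The Laplacians converge weakly in $L^2$, and $1/u$ converges locally uniformly. So the right side converges, with bounds uniform for $t\in[t_0,t_1]$. Its limit is continuous in $t$.

Now $\kappa\to0$, and $[t_0,t_1]$ was arbitrary. So (\ref{Weak}) shows that, for each $t$, the tensor $\Theta=H_t\big(2t\Hess(-\log H_t)-\Id\big)$ on $Y$ satisfies
$$
\int\Theta(\nabla\phi,\nabla\phi)\ge0\qquad\text{for all admissible }\phi .
$$

It remains to make this pointwise. If $\chi$ and $\psi$ are admissible, so are $\lambda^{-1}\chi\cos\lambda\psi$ and $\lambda^{-1}\chi\sin\lambda\psi$. Adding the two inequalities and letting $\lambda\to\infty$ gives
$$
\int\chi^2\,\Theta(\nabla\psi,\nabla\psi)\ge0 .
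$$
Admissible functions form a vector space. They approximate every compactly supported Lipschitz function on $Y$, uniformly and in $W^{1,2}$, with supports in a fixed ball. To see this, lift the function to uniformly Lipschitz functions $\psi_i$ on $M_i$, form $\epsilon^{-1}\int_\epsilon^{2\epsilon}P_s\psi_i\,ds$, and multiply by the cutoff functions of [ChCo1]. These cutoffs have bounded gradient and Laplacian, and we may assume from the outset that they converge.

It follows that $\Theta(\nabla\psi,\nabla\psi)\ge0$ almost everywhere for each admissible $\psi$. The gradients of countably many such $\psi$ are dense in almost every tangent space, so $\Theta\ge0$.
\ProofEnd

\subsection{The Proof of the Rigidity Theorem}

\noindent{\bf Proof of Theorem~\ref{Rigid}:}
We work on an asymptotic cone $Y$. The volume bounds follow from Lemma~\ref{Fisher} and (\ref{SW}), since $\nu(B_1(y))=1$.

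Let $f=-\log H_t$. Integrate (\ref{Idelta}) in time and let $\delta\to0$. By Fatou's lemma and Lemma~\ref{Fisher}, for all $0<t_0<t_1$,
\begin{equation}\label{Upper}
\int_{t_0}^{t_1}\!\!\int\Big(|\Hess f|^2+\tfrac1n(\Delta f-\tr\Hess f)^2\Big)H_t\,dt\le\int_{t_0}^{t_1}\frac k{4t^2}\,dt .
\end{equation}
Proposition~\ref{Convex} gives $|\Hess f|^2\ge(\dim Y)/4t^2$. Hence $\dim Y\le k$.

Now suppose $\dim Y=k$. Then equality holds throughout. So for almost every $t$, the function $\Phi_t=2tf$ satisfies
\begin{equation}\label{Cone}
\Hess\Phi_t=\Id,\qquad\Delta\Phi_t=k .
\end{equation}
Fix such a $t$ and a nonnegative $v\in\cA$ with compact support. By (\ref{Boch}), the symmetric form
$$
Q(\phi,\psi)=\Gamma_v(\phi,\psi)-\int\ip{\Hess\phi}{\Hess\psi}v
$$
is nonnegative. It depends only on the values of its arguments near the support of $v$, so we may insert $\Phi_t$. By (\ref{Cone}),
\begin{align*}
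Q(\Phi_t,\psi)&=\int\Big(k\,\dv(v\nabla\psi)-\ip{\nabla\psi}{\nabla v}-v\,\tr\Hess\psi\Big)\\
&=\int(\Delta\psi-\tr\Hess\psi)\,v .
\end{align*}
In particular $Q(\Phi_t,\Phi_t)=0$. By Cauchy-Schwarz, $Q(\Phi_t,\psi)=0$ for every $\psi\in\cA$. As $v$ was arbitrary, $\Delta\psi=\tr\Hess\psi$, and so $|\Hess\psi|^2\ge(\Delta\psi)^2/k$.

Thus (\ref{Boch}) gives the Bochner inequality of dimension $k$, and $Y$ is an $\RCD(0,k)$ space [EKS]. On an $\RCD(0,k)$ space of rectifiable dimension $k$, the measure is a multiple of $\mathcal H^k$ [BGHZ].

Finally, let $d=d(y,\cdot)$. By (\ref{Gauss}), with $\epsilon$ arbitrarily small, $\Phi_t\to d^2/2$ locally uniformly as $t\to0$. Hence $\Delta(d^2/2)=k$ weakly. Testing against $\zeta(d)$, for Lipschitz $\zeta$ with compact support in $[0,\infty)$, gives
$$
\int d\,\zeta'(d)=-k\int\zeta(d).
$$
Therefore $\nu(B_r(y))=r^k$ for all $r$. An $\RCD(0,k)$ space in which $\nu(B_r(y))/r^k$ is constant is a metric cone with vertex $y$, by the theorem of De Philippis and Gigli [DeGi].
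\ProofEnd

\noindent{\bf Proof of Theorem~\ref{Main}:}
Let $Y$ be the limit along $R_i$. By Theorem~\ref{Dim}, $R_i^{\dim Y}=O(R_i^k)$, so $\dim Y\le k$. If equality holds, then $M$ has minimal volume growth of order $k$, and Theorem~\ref{Rigid} applies.
\ProofEnd

\section{Quadratic Volume Growth and the Fundamental Group}

A point $y\in Y$ is a {\em pole} if every other point lies on a ray from $y$. Sormani proved that $\pi_1(M)$ is finitely generated if the base point of every asymptotic cone is a pole [So2, Theorem 11]. We will also use the classification of noncompact limit spaces of dimension one. Such a space is a line or a half-line, and its measure has a positive continuous density in the interior [KiLa].

\medskip\noindent{\bf Proof of Theorem~\ref{Milnor}:}
By Theorem~\ref{Main}, every asymptotic cone has dimension one or two. Those of dimension two are metric cones with vertex $y$, so $y$ is a pole. Among those of dimension one, $y$ fails to be a pole only for $(Y,y)=([0,\infty),a)$ with $a>0$. Suppose such a cone occurs, along the scales $R_i$.

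If $M$ also has a cone of dimension two, then it has minimal volume growth of order two. Theorem~\ref{Rigid} then gives $\nu(B_r(a))\le Cr^2$ on $[0,\infty)$. This is impossible for small $r$, since the density of $\nu$ is positive at $a$.

So all the cones have dimension one, and we finish with an argument from [Ye]. Take minimal geodesics $\gamma_i$ in $M$ whose rescalings converge to $[0,2a]$. Then $d_i=d(p,\gamma_i)=o(R_i)$, while both ends of $\gamma_i$ are at distance comparable to $R_i$ from $p$.

If a subsequence of $d_i$ is bounded, then $M$ contains a line, and so does $Y$, which is false. Otherwise a subsequence of $d_i^{-1}M$ converges to a cone containing a line that misses the base point. By the splitting theorem of [ChCo1], this cone is $\RR\times Z$, where $Z$ is not a point. Its dimension is at least two, a contradiction.

Hence every base point is a pole.
\ProofEnd

\begin{remark}{\em
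The proof shows that, under minimal volume growth of order two, every asymptotic cone is a metric cone. For order $k\ge3$ we have not determined whether the same holds for cones of dimension less than $k$. Proposition~\ref{Convex} applies to them, but the matching upper bound on the Hessian is missing.}
\end{remark}

\section*{References}
\small
\begin{description}\setlength{\itemsep}{0pt}
\item[{[AGS]}] L. Ambrosio, N. Gigli, G. Savar\'e, Calculus and heat flow in metric measure spaces and applications to spaces with Ricci bounds from below, Invent. Math. 195 (2014).
\item[{[AmHo]}] L. Ambrosio, S. Honda, New stability results for sequences of metric measure spaces with uniform Ricci bounds from below, in {\em Measure Theory in Non-Smooth Spaces}, De Gruyter, 2017.
\item[{[AHT]}] L. Ambrosio, S. Honda, D. Tewodrose, Short-time behavior of the heat kernel and Weyl's law on $\RCD^*(K,N)$ spaces, Ann. Global Anal. Geom. 53 (2018).
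\item[{[BGHZ]}] C. Brena, N. Gigli, S. Honda, X. Zhu, Weakly non-collapsed RCD spaces are strongly non-collapsed, J. Reine Angew. Math. 794 (2023).
\item[{[BNS]}] E. Bru\`e, A. Naber, D. Semola, Fundamental groups and the Milnor conjecture, Ann. of Math. 201 (2025).
\item[{[BPS]}] E. Bru\`e, E. Pasqualetto, D. Semola, Rectifiability of $\RCD(K,N)$ spaces via $\delta$-splitting maps, Ann. Fenn. Math. 46 (2021).
\item[{[ChCo1]}] J. Cheeger, T. Colding, Lower bounds on Ricci curvature and the almost rigidity of warped products, Ann. of Math. 144 (1996).
\item[{[ChCo2]}] J. Cheeger, T. Colding, On the structure of spaces with Ricci curvature bounded below I, J. Differential Geom. 46 (1997).
\item[{[ChKo]}] B. Chow, R. Koirala, The Fisher metric of the Ricci flow heat kernel, arXiv:2608.14478.
\item[{[CoNa]}] T. Colding, A. Naber, Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications, Ann. of Math. 176 (2012).
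\item[{[DeGi]}] G. De Philippis, N. Gigli, From volume cone to metric cone in the nonsmooth setting, Geom. Funct. Anal. 26 (2016).
\item[{[EKS]}] M. Erbar, K. Kuwada, K.-T. Sturm, On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces, Invent. Math. 201 (2015).
\item[{[Ge]}] J. Ge, Heat kernel geometry and Gromov's volume growth conjecture, arXiv:2608.13553.
\item[{[Gi]}] N. Gigli, Nonsmooth differential geometry, Mem. Amer. Math. Soc. 251 (2018).
\item[{[Han]}] B.-X. Han, Ricci tensor on $\RCD^*(K,N)$ spaces, J. Geom. Anal. 28 (2018).
\item[{[JLZ]}] R. Jiang, H. Li, H. Zhang, Heat kernel bounds on metric measure spaces and some applications, Potential Anal. 44 (2016).
\item[{[KiMi]}] Y.-H. Kim, E. Milman, A generalization of Caffarelli's contraction theorem via (reverse) heat flow, Math. Ann. 354 (2012).
\item[{[KiLa]}] Y. Kitabeppu, S. Lakzian, Characterization of low dimensional $\RCD^*(K,N)$ spaces, Anal. Geom. Metr. Spaces 4 (2016).
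\item[{[LiYau]}] P. Li, S.-T. Yau, On the parabolic kernel of the Schr\"odinger operator, Acta Math. 156 (1986).
\item[{[NPZ]}] D. Navarro, J. Pan, X. Zhu, On the topology of manifolds with nonnegative Ricci curvature and linear volume growth, arXiv:2410.15488.
\item[{[Ni]}] L. Ni, The entropy formula for linear heat equation, J. Geom. Anal. 14 (2004).
\item[{[PaWe]}] J. Pan, G. Wei, Examples of Ricci limit spaces with non-integer Hausdorff dimension, Geom. Funct. Anal. 32 (2022).
\item[{[Ren]}] T. Ren, The regular set of Ricci limit spaces, arXiv:2610.41449.
\item[{[So1]}] C. Sormani, The almost rigidity of manifolds with lower bounds on Ricci curvature and minimal volume growth, Comm. Anal. Geom. 8 (2000).
\item[{[So2]}] C. Sormani, Nonnegative Ricci curvature, small linear diameter growth and finite generation of fundamental groups, J. Differential Geom. 54 (2000).
\item[{[WuYa]}] N. Wu, Z. Yan, Pr\"ufer $2$-group and Milnor's conjecture on fundamental groups, arXiv:2608.15505.
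\item[{[Yau]}] S.-T. Yau, Some function-theoretic properties of complete Riemannian manifold and their applications to geometry, Indiana Univ. Math. J. 25 (1976).
\item[{[Ye]}] Z. Ye, Volume growth and asymptotic cones of manifolds with nonnegative Ricci curvature, arXiv:2510.06765.
\end{description}

\end{document}
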